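\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\O{\mathcal{O}}
\def\Rscr{\mathscr{R}}
\def\Uscr{\mathscr{U}}
\def\Vscr{\mathscr{V}}
\def\Xscr{\mathscr{X}}
\def\one{\mathbf{1}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\ov[1]{\overline{#1}}
\newcommand\wt[1]{\widetilde{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand\avol{\widehat{\vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Uniform bounds for the returns of orbits of polynomial automorphisms}
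\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a regular polynomial automorphism $f$ of $\C^k$, such as a H\'enon map, and an algebraic curve $C$, we count the times at which a non-periodic orbit of $f$ lies on $C$.

First, we prove that their number is bounded in terms of $k$, $\deg f$ and $\deg C$ alone. This is a uniform form of Bell's dynamical Mordell--Lang theorem. It yields an analogue, for all polynomial automorphisms of the plane, of W.~Schmidt's theorem on the zeros of linear recurrences.

Second, we obtain uniform bounds for subvarieties of any dimension under products of H\'enon maps, or of rational functions, with pairwise distinct degrees. The proofs compare canonical heights on fibered powers and require no non-degeneracy assumption.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Orbits on curves and uniform dynamical Mordell--Lang}
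\subsubsection{Background and motivation}
Let $f$ be a polynomial automorphism of $\C^k$, let $z$ be a point and $V$ a subvariety. The \emph{return set} is
\[
\Rscr(f,z,V)\coloneqq\{n\in\Z\mid f^n(z)\in V\}.
\]
When $f$ is linear and $V$ is a hyperplane, this is the zero set of a linear recurrence. By the Skolem--Mahler--Lech theorem it is then a finite union of points and arithmetic progressions. Bell \cite{Bell} proved the same for every $f$ and $V$. His theorem is a case of the dynamical Mordell--Lang conjecture of Ghioca and Tucker \cite{GT09}, which is also known for \'etale maps \cite{BGT} and for polynomial endomorphisms of the plane \cite{XiePlane}.

The classical theorems have uniform versions. Schmidt \cite{Schmidt} bounded the number of points and progressions in the zero set of a linear recurrence in terms of its order only. For abelian varieties, the uniform Mordell--Lang conjecture was established by Dimitrov, Gao, Ge, Habegger and K\"uhne \cite{DGH,Kuhne,GGK}. The \emph{uniform dynamical Mordell--Lang problem} asks for a bound of this kind for $\Rscr(f,z,V)$, depending only on $k$ and on the degrees of $f$ and $V$.

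Ostafe and Sha \cite{OS} began the quantitative study of return sets. They obtained explicit bounds for special maps, mainly of monomial type, by reduction to exponential equations. Bell, Ghioca and Satriano \cite{BGS} fixed an \'etale map and a point, and found a bound that is uniform as $V$ runs over the fibers of a fixed morphism. Xie \cite{XieAround} proved a uniform version of the weak conjecture, which concerns the density of return sets. Bell's $p$-adic method depends on a prime of good reduction and on the field of definition of $z$. We know of no earlier bound in terms of the degrees alone, even for quadratic H\'enon maps and lines.

\subsubsection{Dynamical settings and main results}
Following Sibony \cite{Sibony}, a polynomial automorphism $f$ of $\A^k$ of degree at least $2$ is \emph{regular} if the extensions of $f$ and $f^{-1}$ to $\P^k$ have disjoint indeterminacy sets. Compositions of H\'enon maps $(x,y)\mapsto(y,p(y)-\delta x)$, with $\deg p\geq2$ and $\delta\neq0$, are regular. Subvarieties of $\C^k$ may be reducible, and their degree is the sum of the degrees of their components. Our first result solves the uniform problem for curves, in every dimension.

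\begin{thm}\label{MainCurve}
For all $k\geq2$ and $D\geq2$ there is an integer $N=N(k,D)$ with the following property. Let $f$ be a regular polynomial automorphism of $\C^k$ and let $C\subset\C^k$ be a curve, both of degree at most $D$. Then $\#\Rscr(f,z,C)\leq N$ for every non-periodic point $z\in\C^k$.
\end{thm}

For example, a non-periodic complex sequence satisfying $u_{n+1}=p(u_n)-\delta u_{n-1}$ takes each value a number of times that is bounded in terms of $\deg p$ only. In the plane, Theorem~\ref{MainCurve} and Schmidt's theorem together cover all automorphisms.

\begin{thm}\label{MainPlane}
For every $D\geq1$ there is an integer $N=N(D)$ with the following property. Let $f$ be any polynomial automorphism of $\C^2$ and let $C$ be a curve, both of degree at most $D$. For every non-periodic point $z$, the set $\Rscr(f,z,C)$ is a union of at most $N$ points and arithmetic progressions. If the orbit of $z$ is Zariski dense, then $\#\Rscr(f,z,C)\leq N$.
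\end{thm}

The bound has to grow with $D$, since any $D(D+3)/2$ points of the plane lie on a curve of degree $D$. Our proof does not give an explicit value of $N$.

\subsubsection{Forward and backward heights along an orbit}
A regular automorphism defined over $\Qbar$ has two canonical heights $\hat h^+$ and $\hat h^-$ (see \cite{Kawaguchi,Lee}). Dujardin and Favre \cite{DF} compared them on a curve containing many periodic points. Our starting point is the work of Y.~Zhang \cite{Zhang}, who carried this comparison over to families. He obtained uniform bounds for periodic points on curves by passing to a fibered power, using Call--Silverman type inequalities and Siu's criterion.

At periodic points both heights vanish. We use them along an infinite orbit, where they move in opposite directions:
\[
\hat h^+(f^n(z))=d_+^{\,n}\,\hat h^+(z),\qquad \hat h^-(f^n(z))=d_-^{-n}\,\hat h^-(z),\qquad d_\pm\coloneqq\deg f^{\pm1}.
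\]
Let $\Lambda$ parameterize the pairs $(f,C)$. A choice of $M$ returns gives a point of the $M$-th fibered power of the universal curve, a variety of dimension $\dim\Lambda+M$ that carries $2M$ heights. If there are many returns, we can choose $M$ of them so that these $2M$ heights have pairwise different orders of magnitude. Theorem~\ref{MainScales} below shows that this is impossible once $M\geq\dim\Lambda+2$.

\subsection{Subvarieties of higher dimension}
The same count applies whenever the number of canonical heights with distinct growth rates exceeds the dimension of the subvariety.

\begin{thm}\label{MainProduct}
For all $k,D\geq2$ there is an integer $N$ with the following property. Let $f=f_1\times\dots\times f_s$ act on $\C^k$, where each $f_j$ is a regular polynomial automorphism of degree at most $D$. Suppose that the numbers $\deg f_j$ are pairwise distinct, and that so are the numbers $\deg f_j^{-1}$. Let $V\subset\C^k$ be a subvariety of dimension less than $2s$ and degree at most $D$. If no component of $z=(z_1,\dots,z_s)$ is periodic, then $\#\Rscr(f,z,V)\leq N$.
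\end{thm}

For products of H\'enon maps with distinct degrees we have $k=2s$, so the theorem applies to \emph{every} proper subvariety. The diagonal under $f_1\times f_1$ shows that the assumption on the degrees cannot simply be dropped. There is also a version for non-invertible maps.

\begin{thm}\label{MainSplit}
For all $s\geq1$ and $D\geq2$ there is an integer $N$ with the following property. Let $f_1,\dots,f_s\in\Qbar(x)$ have pairwise distinct degrees between $2$ and $D$. Let $V\subset(\P^1_{\Qbar})^s$ be a hypersurface of degree at most $D$ in each variable. If $z_j\in\P^1(\Qbar)$ is not preperiodic for $f_j$ for any $j$, then $(f_1^n(z_1),\dots,f_s^n(z_s))\in V$ for at most $N$ integers $n\geq0$.
\end{thm}

We do not treat subvarieties of dimension at least $2$ under a single regular automorphism.

\subsection{Height inequalities}
\subsubsection{Other related works}
Xie and Yang \cite{XieYang} used heights growing at different rates to prove cases of the dynamical Mordell--Lang conjecture for a fixed map. Uniform statements are usually derived from height inequalities on \emph{non-degenerate} subvarieties, as in \cite{DGH,YZ,Zhang,GTaflin}. Non-degeneracy is a hypothesis in \cite{Zhang}, where it is shown to fail for a family of reversible maps. Gauthier and Y.~Zhang \cite{GZ} have since proved that, in the plane, the curves with infinitely many periodic points all come from reversibility. We use no such classification.

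\subsubsection{Orders of magnitude of nef heights}
We need an inequality that holds on degenerate varieties. It must also have no additive constant, because the heights of the returns can be arbitrarily small. The terms in the next statement are recalled in Section~\ref{sectionadelic}.

\begin{thm}\label{MainScales}
Let $X$ be a quasi-projective variety of dimension $n$ over a number field. Let $h_1,\dots,h_q$ be the heights of nef adelic line bundles on $X$, with $q\geq n+2$. Then there is $c\geq1$ such that, for every $x\in X(\Qbar)$ at which all these heights are positive, there are indices $i\neq j$ with
\[
h_i(x)\leq h_j(x)\leq c\,h_i(x).
\]
\end{thm}

The constant function $1$ and the $n$ coordinate heights on $(\P^1)^n$ show that $n+2$ is optimal. As in \cite{YZ,Zhang}, small sections are produced by Yuan's arithmetic version of Siu's inequality. They must vanish to high order at a point that violates the desired inequality. This is a standard device, used in the study of successive minima in \cite{Ballay,QuYin}. We turn this vanishing into a subvariety on which the line bundles are still more degenerate, by a B\'ezout estimate in the spirit of Demailly's self-intersection inequality \cite{Demailly}.

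\subsection{Outline}
Section~\ref{sectionadelic} recalls the facts on adelic line bundles that we use. Section~\ref{sectionvanishing} contains two lemmas on orders of vanishing, from which we derive Theorem~\ref{MainScales} in Section~\ref{sectioninequality}. In Section~\ref{sectioncanonical} we construct the canonical adelic line bundles of a family of regular automorphisms. The dynamical theorems are proved in Section~\ref{sectionproof}.

\section{Adelic line bundles on quasi-projective varieties}\label{sectionadelic}
\subsection{Definitions}
We follow Yuan and S.-W.~Zhang \cite{YZ}. In Sections~\ref{sectionadelic}--\ref{sectioncanonical}, varieties are geometrically integral and quasi-projective over a number field $\K$, which we enlarge when needed. Sections and volumes on a non-normal variety are taken on its normalization. Line bundles have rational coefficients and are written additively, and multiples $m$ are always sufficiently divisible.

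An \emph{adelic line bundle} $\ov L$ on $X$ is given by a $\Q$-line bundle on a quasi-projective model $\Uscr$ of $X$ over $\Z$, together with a Cauchy sequence of hermitian extensions to projective compactifications of $\Uscr$. Here Cauchy means that the difference of two far terms lies between $-\varepsilon$ and $\varepsilon$ times a fixed \emph{boundary divisor}. This is an effective arithmetic divisor, supported on the whole complement of $\Uscr$, with positive Green function. We call $\ov L$ \emph{nef} if the extensions can be chosen nef (``strongly nef'' in \cite{YZ}). The generic fibers of the extensions define the \emph{geometric part} $\wt L$. These notions are compatible with sums and pull-backs.

At each place $v$, the bundle $\ov L$ has a continuous metric. At the integral points of $\Uscr$ it is the model metric. These metrics define a height $h_{\ov L}$ on $X(\Qbar)$, which is non-negative if $\ov L$ is nef. We write $\one$ for the trivial bundle with $\|1\|_v=e^{-1}$ at the archimedean places. It is nef and $h_\one=1$.

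A section of $\wt L$ is \emph{small} if its norm is at most $1$ everywhere, at every place. We write $\ov L\preceq\ov M$ if a positive multiple of $\ov M-\ov L$ has a non-zero small section. In that case $h_{\ov L}\leq h_{\ov M}$ outside the zeros of the section.

\subsection{Intersection numbers and volumes}
Let $n=\dim X$. Intersection numbers of $n+1$ nef adelic line bundles, or of $n$ geometric parts, are limits of intersection numbers on models \cite[\S4.1]{YZ}. They are multilinear and non-negative. We divide arithmetic intersection numbers by $[\K:\Q]$, so that
\[
\ov L_1\cdots\ov L_n\cdot\one=\wt L_1\cdots\wt L_n .
\]
We append ``$\cdot\,W$'' to a product computed on a subvariety $W$. Let $\beta$ be a product of $n$ nef adelic line bundles. The induction formula on models gives the following two facts.
\begin{itemize}
\item[(I1)] If $\ov L\preceq\ov M$ are nef, then $\ov L\cdot\beta\leq\ov M\cdot\beta$.
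\item[(I2)] If $\ov M$ comes from a nef model and $Z$ is a component of the zero set of a non-zero small section of $\ov M$, then $\beta\cdot Z\leq\ov M\cdot\beta$.
\end{itemize}

The volumes
\[
\vol(\wt L)=\lim_m\frac{\dim H^0(X,m\wt L)}{m^n/n!},\qquad
\avol(\ov L)=\lim_m\frac{\log\#\{\text{small sections of }m\ov L\}}{[\K:\Q]\,m^{n+1}/(n+1)!}
\]
exist and are the limits of the volumes of the models \cite[Theorem 5.2.1]{YZ}. If $\wt L$ is nef then $\vol(\wt L)=\wt L^n$. If $\ov L,\ov M$ are nef and $\tau\geq0$ is rational, then
\begin{equation}\label{Siu}
\avol(\ov L-\ov M+\tau\one)\geq\ov L^{n+1}-(n+1)\,\ov L^n\cdot\ov M+(n+1)\,\tau\vol(\wt L-\wt M).
\end{equation}
For $\tau=0$ this is \cite[Theorem 5.2.2]{YZ}, and the general case has the same proof. Indeed, on ample models Yuan \cite[Theorem 2.2]{Yuan} proved that the first two terms bound from below the volume defined by the Euler characteristic of the lattice of sections. Adding $\tau\one$ increases that volume by the last term, and by Minkowski's theorem it is at most $\avol$. One then passes to the limit. In particular,
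\begin{equation}\label{Siubig}
\ov L^{n+1}>(n+1)\,\ov L^n\cdot\ov M\quad\Longrightarrow\quad\ov M\preceq\ov L .
\end{equation}

\section{Vanishing lemmas}\label{sectionvanishing}
\subsection{Small sections at a point of negative height}
\begin{lem}\label{Schwarz}
Let $\ov E$ and $\ov J$ be adelic line bundles on a smooth variety $V$, and let $x\in V(\K)$ satisfy $h_{\ov E}(x)<0$. There are $\delta,\varepsilon_0>0$ such that, for all rational $0<\varepsilon\leq\varepsilon_0$, every non-zero small section $s$ of $m(\ov E+\varepsilon\ov J)$ satisfies $\ord_x s\geq\delta m$.
\end{lem}

\begin{proof}
Shrink $V$ so that the underlying bundles are trivial and there are \'etale coordinates $u$ vanishing at $x$. Then $s$ is a regular function with $\log|s|_v\leq m(g_v+\varepsilon g'_v)$, where $g_v,g'_v$ are the Green functions of $\ov E,\ov J$. We have $h_{\ov E}(x)=\sum_vn_vg_v(x)$ with $n_v=[\K_v:\Q_v]/[\K:\Q]$, and likewise for $\ov J$.

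Put $\eta=-h_{\ov E}(x)/4$. For each $v$, choose a polydisk $\{\|u\|_v<\rho_v\}$ around $x$, with $\rho_v\leq1$, on which $g_v$ and $g'_v$ exceed their values at $x$ by at most $\eta_v$. For all but finitely many $v$ we can take $\rho_v=1$ and $\eta_v=0$, since the residue disk of $x$ consists of integral points of the model. By continuity at the other places, we can arrange that $\sum n_v\eta_v\leq\eta$ and that $\rho\coloneqq-\sum n_v\log\rho_v>0$. Choose $\varepsilon_0\leq1$ with $\varepsilon_0|h_{\ov J}(x)|\leq\eta$.

Let $a\in\K^*$ be a Taylor coefficient of $s$ of order $\mu=\ord_xs$. Cauchy's estimate gives
\[
\log|a|_v\leq m\big(g_v(x)+\varepsilon g'_v(x)+2\eta_v\big)-\mu\log\rho_v .
\]
By the product formula, $0\leq m(-4\eta+\eta+2\eta)+\mu\rho$. Take $\delta=\eta/\rho$.
\end{proof}

\subsection{From high vanishing to a subvariety}
The next lemma is purely geometric. It has to allow singularities, because we apply it to subvarieties that we do not control. A \emph{divisor over} $W$ is a prime divisor on a smooth variety that is proper and birational over $W$. Its \emph{center} is its image in $W$. We use two known results.
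\begin{itemize}
\item \emph{Izumi's theorem} \cite{Rees}. If $W$ is normal and $G,G'$ are divisors over $W$ with the same center $Y$, then $\ord_G\leq c\ord_{G'}$ on $\O_{W,Y}$ for some constant $c$.
\item \cite[Theorem B]{ELMNP}. Let $\Xi$ be a big $\Q$-divisor on a smooth projective variety. Let $Z$ be an irreducible subvariety of the stable base locus of $\Xi+R$, for some ample $\Q$-divisor $R$. Then there is $\sigma>0$ such that every effective $\Q$-divisor $\Q$-linearly equivalent to $\Xi$ has multiplicity at least $\sigma$ along $Z$.
\end{itemize}

\begin{lem}\label{Bezout}
Let $W$ be a normal variety over $\Qbar$, let $x\in W(\Qbar)$, and let $\wt L,\wt J$ be geometric parts of nef adelic line bundles. Suppose that there are a divisor $G_0$ over $W$ whose center contains $x$, and $\delta_0>0$, with the following property: for all small rational $\varepsilon>0$, some multiple $m(\wt L+\varepsilon\wt J)$ has a non-zero section $s$ with $\ord_{G_0}s\geq\delta_0m$.

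Then there are a subvariety $Y\subset W$ through $x$, of codimension $i\geq1$, and $\delta>0$ such that
\[
\delta^i\,\beta\cdot Y\leq\wt L^i\cdot\beta
\]
for every product $\beta$ of $\dim Y$ geometric parts of nef adelic line bundles.
\end{lem}

\begin{proof}
\textbf{Step 0: Models.}
Replace $W$ by an affine neighborhood of $x$ on which the underlying bundles are trivial. Choose a normal projective compactification $W_0$ whose boundary is the support of an ample effective divisor $\Delta$. Then $\wt L$ is a limit of nef $\Q$-divisors $L_l$, supported on the boundaries of normal compactifications $W_l\to W_0$. After passing to a subsequence and adding small multiples of $\Delta$, we may assume that
\[
L_l\geq L_{l+1}+\varepsilon_l\Delta\qquad\text{for some }\varepsilon_l>0 .
\]
The spaces $S_l(m)\coloneqq H^0(W_l,mL_l)\subset\O(W)$ then decrease with $l$.

Call a divisor $G$ over $W$ \emph{heavy} if there is $\delta>0$ such that, for every $l$, some $S_l(m)$ contains a non-zero $s$ with $\ord_Gs\geq\delta m$. Since $L_l\geq\wt L+\varepsilon_l\Delta$ and $\wt J$ is bounded by a multiple of $\Delta$, the divisor $G_0$ is heavy.

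\textbf{Step 1: Choice of $Y$.}
Among the centers of heavy divisors that contain $x$, let $Y$ have maximal dimension. Let $V\to W$ be a log resolution of the ideal of $Y$. This ideal defines a divisor on $V$; let $\Theta$ be the part of it whose components dominate $Y$. By Izumi's theorem there is a rational $\delta>0$ such that
\begin{equation}\label{heavy}
\text{for every $l$, some $S_l(m)$ contains $s\neq0$ with }\dv(s)\geq\delta m\,\Theta\text{ on }V .
\end{equation}

Fix $l$ and a smooth projective compactification $V_l$ of $V$ that maps to $W_l$. We keep the letters $Y$ and $\Theta$ for their closures, and we omit pull-backs from the notation. The divisor $\Xi\coloneqq L_l-\delta\Theta$ on $V_l$ is big, because $\Xi-\varepsilon_l\Delta$ is $\Q$-effective by \eqref{heavy} for $l+1$.

Let $R$ be an ample $\Q$-divisor on $V_l$. We claim that no component $Z$ of the stable base locus of $\Xi+R$ has an image in $W_l$ that strictly contains $Y$. Such a $Z$ would meet $V$ and would not lie in $\Theta$. For $l'\geq l$, take $s\in S_{l'}(m)$ as in \eqref{heavy}. Then $\Xi+\frac1m\dv(s)$ is effective, so $\ord_Zs\geq\sigma m$ with $\sigma>0$ independent of $l'$. Thus the divisor obtained by blowing up $Z$ is heavy, against the maximality of $Y$.

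\textbf{Step 2: Decomposition.}
Choose a multiple of $\Xi+R$ whose base locus is the stable one. Let $V'\to V_l$ be a log resolution of its base ideal and of the ideal of the closure of $Y$ in $W_0$. Call a prime divisor of $V'$ \emph{central} if its image in $W_l$ is $Y$, and \emph{distant} if this image does not contain $Y$. By Step 1,
\[
L_l+R=P+F+F',
\]
where $P$ is nef, $F$ and $F'$ are effective, $F$ is central, $F'$ is distant, and $F+F'\geq\delta\Theta$.

The ideal of $Y$ defines a divisor $\Gamma+\Gamma'$ on $V'$, with $\Gamma$ central and $\Gamma'$ distant. Since $\Gamma$ is also the central part of $\Theta$, we have $F\geq\delta\Gamma$. For $e$ large, $Q\coloneqq e\Delta-\Gamma-\Gamma'$ is nef.

\textbf{Step 3: Intersection numbers.}
Let $\beta$ be a product of $\dim Y$ nef $\Q$-divisors on $W_l$. Consider an intersection number on $V'$ that contains $\beta$ and a central divisor as factors. It vanishes if one of the other factors is distant or is pulled back from $W_l$, by the projection formula. In such a number we may therefore replace $P$ by $R-F$, and $Q$ by $-\Gamma$. Put
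\[
c_j\coloneqq\Gamma\cdot P^j\cdot Q^{i-1-j}\cdot\beta,\qquad0\leq j\leq i-1 .
\]
The cycle $\Gamma\cdot(-\Gamma)^{i-1}$ pushes forward to $Y$ times the multiplicity of $W$ along $Y$ \cite[\S4.3]{Fulton}. Hence $c_0\geq\beta\cdot Y$. For $j\geq1$, since $R$, $P$ and $Q$ are nef,
\begin{align*}
c_j&=\Gamma\cdot(R-F)\cdot P^{j-1}\cdot Q^{i-1-j}\cdot\beta\geq F\cdot(-\Gamma)\cdot P^{j-1}\cdot Q^{i-1-j}\cdot\beta\\
&=F\cdot P^{j-1}\cdot Q^{i-j}\cdot\beta\geq\delta c_{j-1}.
\end{align*}
As $L_l+R$ and $P$ are nef with effective difference, we obtain
\[
(L_l+R)^i\cdot\beta\geq(L_l+R)\cdot P^{i-1}\cdot\beta\geq F\cdot P^{i-1}\cdot\beta\geq\delta c_{i-1}\geq\delta^i\,\beta\cdot Y .
\]
Let $R\to0$. Neither $Y$ nor $\delta$ changes if $W_l$ is replaced by a higher compactification. So we may assume that $W_l$ also carries the $l$-th approximations of any given adelic factors, and let $l\to+\infty$.
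\end{proof}

\section{Height inequalities for nef adelic line bundles}\label{sectioninequality}
\subsection{Notations}\label{notations}
Let $X$ be a variety of dimension $n$. After shrinking it, fix an \'etale map $(t_1,\dots,t_n)\colon X\to\A^n$. Let $\ov H_i$ be the pull-back by $t_i$ of $\O_{\P^1}(1)$ with its standard metric, so that $h_{\ov H_i}$ is the Weil height of $t_i$. Put
\[
\ov H_0\coloneqq\one,\qquad\ov H\coloneqq\ov H_0+\dots+\ov H_n .
\]
On every subvariety $W$, of dimension $w$, the following hold.
\begin{itemize}
\item[(H1)] $\wt H^w\cdot W>0$, and hence $\ov H^{w+1}\cdot W>0$.
\item[(H2)] An intersection number in which some $\ov H_i$ occurs twice is zero.
\end{itemize}
The first holds because $\wt H$ is a quasi-finite pull-back of an ample class. The second follows from the projection formula, since the standard metric on $\P^1$ has self-intersection zero. The \emph{numerical dimension} of a nef adelic line bundle $\ov L$ is
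\[
\nu(\ov L)\coloneqq\max\{a\mid\ov L^a\cdot\ov H^{n+1-a}>0\}\in\{0,\dots,n+1\}.
\]
It does not decrease when a nef bundle is added to $\ov L$.

\begin{thm}\label{domination}
Let $\ov A,\ov B$ be nef adelic line bundles on $X$ and put $\ov S=\ov A+\ov B$. If $\nu(\ov S)=\nu(\ov A)$, then there is $c>0$ such that $h_{\ov S}\leq c\,h_{\ov A}$ on a non-empty Zariski open subset of $X$.
\end{thm}

\subsection{Proof of Theorem \ref{domination}}
Put $\nu=\nu(\ov A)$ and $r=n+1-\nu$. By (H2) there is a set $I\subset\{0,\dots,n\}$ with $r$ elements such that $\ov A^\nu\cdot\Pi>0$, where $\Pi\coloneqq\prod_{i\in I}\ov H_i$. If possible, we choose $I$ containing $0$. Put $\ov J\coloneqq\sum_{i\in I}\ov H_i$. Then $(\ov A+\ov J)^{n+1}>0$, so \eqref{Siubig} gives an integer $c_0\geq1$ with
\begin{equation}\label{basic}
\ov S+\ov H\preceq c_0(\ov A+\ov J).
\end{equation}
Shrink $X$ so that the corresponding small section has no zero. Then \eqref{basic} holds on every subvariety. If $r=0$ we are done, so assume $r\geq1$. We have to remove $\ov J$ from \eqref{basic}.

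\subsubsection{Case A: $0\in I$}
Put $\ov E\coloneqq c_0\ov A-\ov S$, and suppose that $h_{\ov E}(x)<0$ for some $x\in X(\Qbar)$. Let $W$ be the component through $x$ of
\[
\{t_i=t_i(x)\text{ for all }i\in I\setminus\{0\}\}.
\]
It is smooth of dimension $\nu$. An integer multiple of $t_i-t_i(x)$ is a small section of $\ov H_i+\kappa\one$ for some $\kappa\geq0$. Applying (I2) $r-1$ times, we get
\[
\ov S^{\nu+1}\cdot W\leq\ov S^{\nu+1}\cdot\prod_{i\in I\setminus\{0\}}(\ov H_i+\kappa\one)=0 .
\]
If $\nu=0$ this says that $h_{\ov S}(x)=0$, which contradicts $h_{\ov E}(x)<0$. Assume $\nu\geq1$, and work on $W$ until the end of this case. We have $\ov A^{\nu+1}=\ov A^\nu\cdot\ov S=0$, so \eqref{Siu} gives
\begin{equation}\label{lower}
\avol(\ov E+\varepsilon\one)\geq(\nu+1)\,\varepsilon\vol(\wt E)\qquad\text{for all rational }\varepsilon>0 .
\end{equation}

We now bound the same volume from above. Since $\wt J$ is trivial on $W$, relation \eqref{basic} has two consequences. First, $\wt A^\nu>0$. Second, a multiple of $\wt E-\wt H$ has a section that does not vanish at $x$.

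Take $\delta\leq1$ and $\varepsilon=\varepsilon_0$, which we may assume rational, from Lemma~\ref{Schwarz} applied to $\ov E$ and $\one$. The small sections of $m(\ov E+\varepsilon\one)$ lie in the subspace $T_m\subset H^0(W,m\wt E)$ of sections vanishing at $x$ to order at least $\delta m$. The $\nu$ functions $t_i-t_i(x)$ with $i\notin I$ are local coordinates at $x$, and their monomials of degree less than $\delta m$ are sections of $m\wt H$. Multiplying them by a section of $m(\wt E-\wt H)$ that does not vanish at $x$, we see that
\[
\dim T_m\leq\big(\vol(\wt E)-\delta^\nu+o(1)\big)\,m^\nu/\nu! .
\]

Measure sections by the supremum norm of $m\ov E$ over the archimedean places. The small sections of $m(\ov E+\varepsilon\one)$ have norm at most $e^{\varepsilon m}$. Two distinct ones are at distance at least $1$. Otherwise their difference would give $\ov S+\eta\one\preceq c_0\ov A$ for some $\eta>0$, and intersecting with $\ov A^\nu$ would give $\eta\wt A^\nu\leq0$. Comparing volumes of balls, there are at most $(1+2e^{\varepsilon m})^{[\K:\Q]\dim T_m}$ such sections. Therefore
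\[
\avol(\ov E+\varepsilon\one)\leq(\nu+1)\,\varepsilon\big(\vol(\wt E)-\delta^\nu\big),
\]
which contradicts \eqref{lower}. Thus $h_{\ov S}\leq c_0h_{\ov A}$ on $X$.

\subsubsection{Case B: $0\notin I$}
By the choice of $I$, we now have
\begin{equation}\label{caseB}
\ov A^\nu\cdot\one\cdot\ov H^{r-1}=0 .
\end{equation}
Put $c=(n+2)c_0$. Call a subvariety $W$ of dimension $w$ \emph{degenerate} if
\[
\wt S^a\cdot\wt H^{w-a}\cdot W=0\qquad\text{for all }0\leq a\leq w\text{ with }a>w-r .
\]
By (H1) this forces $w\geq r$. We shall also consider, for $w\geq r$, the arithmetic condition
\begin{equation}\label{star}
\ov S^a\cdot\ov H^{w+1-a}\cdot W=0\qquad\text{for all }w+1-r<a\leq w+1 .
\end{equation}

\textbf{Step 1: If $W$ satisfies \eqref{star}, then $\ov S\preceq c\ov A+\varepsilon\ov J$ on $W$ for all rational $\varepsilon>0$.}
Put $j=w+1-r\geq1$ and compute on $W$. By \eqref{star} and (H2), a monomial of degree $w+1$ in $\ov A$, $\ov S$ and the $\ov H_i$, $i\in I$, vanishes unless each of these $\ov H_i$ occurs exactly once. By \eqref{basic} and (H1) we have $(\ov A+\ov J)^{w+1}>0$, so $\ov A^j\cdot\Pi>0$. By \eqref{basic} and (H2) we also have $\ov A^{j-1}\cdot\ov S\cdot\Pi\leq c_0\,\ov A^j\cdot\Pi$. For $\ov L=c\ov A+\varepsilon\ov J$ this gives
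\begin{align*}
\ov L^{w+1}-(w+1)\,\ov L^w\cdot\ov S
&=\frac{(w+1)!}{j!}\,c^{j-1}\varepsilon^r\big(c\,\ov A^j\cdot\Pi-j\,\ov A^{j-1}\cdot\ov S\cdot\Pi\big)\\
&\geq\frac{(w+1)!}{j!}\,c^{j-1}\varepsilon^r\,(c-jc_0)\,\ov A^j\cdot\Pi>0 .
\end{align*}
We conclude by \eqref{Siubig}.

\textbf{Step 2: $X$ is degenerate.}
Note that $n-r=\nu-1$. For $a>\nu$, the number $\wt S^a\cdot\wt H^{n-a}=\ov S^a\cdot\one\cdot\ov H^{n-a}$ vanishes because $\nu(\ov S)=\nu$. For the same reason $X$ satisfies \eqref{star}. By Step 1 and (I1),
\[
\wt S^\nu\cdot\wt H^{n-\nu}\leq(c\ov A+\varepsilon\ov J)^\nu\cdot\one\cdot\ov H^{r-1},
\]
and the right side tends to $0$ with $\varepsilon$ by \eqref{caseB}.

\textbf{Step 3: Every degenerate $W$ satisfies \eqref{star}.}
On $W$ we have $(\wt S+\varepsilon\wt H)^w=O(\varepsilon^r)$ as $\varepsilon\to0$. If \eqref{star} failed, $(\ov S+\varepsilon\ov H)^{w+1}$ would be at least a positive constant times $\varepsilon^{r-1}$. For any integer $\tau>0$, \eqref{Siubig} would then give $\tau\one\preceq\ov S+\varepsilon\ov H$ on $W$ for some $\varepsilon\leq1$. Intersecting with $\ov H^w$ gives
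\[
\tau\,\wt H^w\cdot W\leq(\ov S+\ov H)\cdot\ov H^w\cdot W ,
\]
which is false for large $\tau$.

\textbf{Step 4: Conclusion.}
Suppose that $h_{\ov S}(x)>c\,h_{\ov A}(x)$ for some $x\in X(\Qbar)$. By Step 2 there are degenerate subvarieties through $x$. Let $W$ be one of minimal dimension $w\geq r\geq1$. Let $W'$ be its normalization, let $V\to W'$ be a resolution, and let $y\in V$ lie above $x$.

By Steps 1 and 3, for every rational $\varepsilon>0$ some $m(c\ov A-\ov S+\varepsilon\ov J)$ has a non-zero small section on $W'$. By Lemma~\ref{Schwarz} it vanishes at $y$ to order at least $\delta_0m$, where $\delta_0>0$ is the same for all small $\varepsilon$. After taking a power, we multiply it by a non-zero section of $m(\wt S+\varepsilon\wt H)$, which exists by (H1). We obtain a section of $m\big(c\wt A+\varepsilon(\wt J+\wt H)\big)$ vanishing at $y$ to order at least $\delta_0m$.

So Lemma~\ref{Bezout} applies on $W'$, with $\wt L=c\wt A$ and with $G_0$ the divisor obtained by blowing up $y$. Let $Y\subset W$ be the image of the resulting subvariety. It contains $x$ and has codimension $i\geq1$. For $0\leq a\leq\dim Y$ with $a>\dim Y-r$, we have $a+i>w-r$, and so
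\[
\delta^i\,\wt S^a\cdot\wt H^{\dim Y-a}\cdot Y\leq c^i\,\wt S^{a+i}\cdot\wt H^{w-a-i}\cdot W=0 .
\]
Thus $Y$ is degenerate, which contradicts the minimality of $W$. Hence $h_{\ov S}\leq c\,h_{\ov A}$ on $X$. \qed

\subsection{Proof of Theorem \ref{MainScales}}
By induction on the dimension, it suffices to prove the statement on a non-empty Zariski open subset. We may therefore use the setting of \S\ref{notations}. Fix an ordering $\ov L_1,\dots,\ov L_q$ of the bundles, and put $\ov A_0=0$ and $\ov A_j=\ov L_1+\dots+\ov L_j$. The $q+1\geq n+3$ numbers $\nu(\ov A_j)$ form a non-decreasing sequence in $\{0,\dots,n+1\}$. Hence $\nu(\ov A_j)=\nu(\ov A_{j+1})$ for some $j<q$. By Theorem~\ref{domination},
\[
h_{j+1}\leq c'(h_1+\dots+h_j)
\]
on a non-empty open subset. There are finitely many orderings, so one open subset and one constant $c'$ serve for all of them.

Given $x$ in this subset, use an ordering with $0<h_1(x)\leq\dots\leq h_q(x)$. Then $j\geq1$ and $h_j(x)\leq h_{j+1}(x)\leq qc'\,h_j(x)$. \qed

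\section{Canonical heights for families of regular automorphisms}\label{sectioncanonical}
Let $\Lambda\subset\A^e$ be a smooth affine variety. Let $f(t,z)=(t,f_t(z))$ be an automorphism of $\Lambda\times\A^k$ such that every $f_t$ is regular, with $\deg f_t^{\pm1}=d_\pm\geq2$. The next proposition extends to families the construction of Kawaguchi and Lee \cite{Kawaguchi,Lee}. For $k=2$, compare the Call--Silverman type inequalities of \cite[\S5]{Zhang}.

\begin{prop}\label{canonical}
There are nef adelic line bundles $\ov L^\pm$ on $\Lambda\times\A^k$ whose heights are
\[
\hat h^\pm(t,z)=\lim_{n\to+\infty}d_\pm^{-n}\,h(f_t^{\pm n}(z)),
\]
where $h$ is the Weil height. We have $\hat h^+\circ f=d_+\hat h^+$ and $\hat h^-\circ f=d_-^{-1}\hat h^-$. Both heights are positive at $(t,z)$ if $z$ is not periodic for $f_t$.
\end{prop}

\begin{proof}
Choose a finite set $\Sigma$ of places, containing the archimedean ones, outside which $\Lambda$ has a smooth affine model over which $f$ and $f^{-1}$ are defined. Put $b_v(t)=\log^+\|t\|_v+1$ for $v\in\Sigma$, and $b_v(t)=\log^+\|t\|_v$ otherwise. Then $\log^+\|z\|_v+b_v(t)$ is the Green function of a boundary divisor.

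We claim that, after enlarging $\Sigma$, there is $\kappa>0$ such that at every place and every point
\begin{align}
\log^+\|f_t^{\pm1}(z)\|_v&\leq d_\pm\log^+\|z\|_v+\kappa b_v(t)&&\text{for both signs,}\label{up}\\
\log^+\|f_t^{\pm1}(z)\|_v&\geq d_\pm\log^+\|z\|_v-\kappa b_v(t)&&\text{for at least one sign.}\label{down}
\end{align}
The first is the triangle inequality. For the second, homogenize the components of $f_t^{\pm1}$ in degree $d_\pm$ with a variable $z_0$. By regularity, these forms and $z_0$ have no common zero in $\Lambda\times\P^k$. By the Nullstellensatz, the ideal they generate over $\O(\Lambda)$ contains $z_1^l,\dots,z_k^l$ for some $l\geq\max(d_+,d_-)$. With $\rho=\max(1,\|z\|_v)$, this gives
\[
\rho^l\leq e^{\kappa'b_v(t)}\max\big\{\rho^{l-1},\ \rho^{l-d_+}\|f_t(z)\|_v,\ \rho^{l-d_-}\|f_t^{-1}(z)\|_v\big\}
\]
for some constant $\kappa'$. Each of the three alternatives implies \eqref{down} if $\kappa\geq\kappa'\max(d_+,d_-)$.

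Put $a_n=\log^+\|f_t^n(z)\|_v$ and $\gamma=\kappa b_v(t)$. We show that
\begin{equation}\label{cauchy}
|a_{n+1}-d_+a_n|\leq d_+(a_0+\gamma)\qquad\text{for all }n\geq0 .
\end{equation}
By \eqref{up} we may assume that $a_{n+1}<d_+a_n-\gamma$, and it is then enough to prove $a_n\leq\max(a_0,\gamma)$. Suppose that $n\geq1$ and $a_n>\gamma$. By \eqref{down} at $f_t^n(z)$, we have $a_{n-1}\geq d_-a_n-\gamma>a_n$. It follows that $a_{n-1}>\gamma$ and $a_n<d_+a_{n-1}-\gamma$, so the same assumptions hold at $n-1$. Descending to $0$ gives $a_0>a_n$, which proves \eqref{cauchy}.

The function $d_+^{-n}a_n$ is the Green function of a nef model divisor, namely $d_+^{-n}$ times the pull-back by $(t,z)\mapsto f_t^n(z)$ of the hyperplane at infinity with its standard metric. By \eqref{cauchy}, these divisors form a Cauchy sequence. Let $\ov L^+$ be the limit. Summing \eqref{cauchy} over all places gives
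\[
\big|\hat h^+(t,z)-d_+^{-n}h(f_t^n(z))\big|\leq\kappa''d_+^{-n}\big(h(z)+h(t)+1\big)
\]
for some constant $\kappa''$. This proves the limit formula, and with it the functional equation. If $\hat h^+(t,z)=0$, the forward orbit of $z$ has bounded height, so $z$ is periodic by Northcott's theorem. The bundle $\ov L^-$ is obtained in the same way from $f^{-1}$.
\end{proof}

\section{Proofs of main theorems}\label{sectionproof}
\subsection{A general bound for return sets}
\begin{prop}\label{criterion}
Let $\Xscr\to\Lambda$ be a morphism of quasi-projective varieties over a number field, and let $f$ be an endomorphism of $\Xscr$ over $\Lambda$. Let $h_1,\dots,h_q$ be heights of nef adelic line bundles on $\Xscr$ such that $h_j\circ f=\lambda_jh_j$, where the $\lambda_j>0$ are pairwise distinct and different from $1$. Let $\Vscr\subset\Xscr$ be a closed subset whose fibers over $\Lambda$ have dimension less than $q$.

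Then there is $N$ such that every $z\in\Xscr(\Qbar)$ with $h_1(z),\dots,h_q(z)>0$ satisfies $f^n(z)\in\Vscr$ for at most $N$ integers $n\geq0$. If $f$ is an automorphism, the same holds with $n\in\Z$.
\end{prop}

\begin{proof}
Put $M=\dim\Lambda+2$. The $M$-th fibered power $X$ of $\Vscr$ over $\Lambda$ satisfies
\[
\dim X\leq\dim\Lambda+M(q-1)=qM-2 .
\]
Pulling back the $q$ bundles by the $M$ projections gives $qM$ nef adelic line bundles on $X$. Let $c$ be a constant for which Theorem~\ref{MainScales} holds on every irreducible component of $X$. It does not depend on $z$.

Put $u_j(n)=\log h_j(f^n(z))=n\log\lambda_j+\log h_j(z)$. Say that $n$ \emph{interferes} with $n'$ if
\[
|u_j(n)-u_{j'}(n')|\leq\log c\qquad\text{for some $j,j'$ with }(j,n)\neq(j',n').
\]
Let $\theta>0$ be the least of the numbers $|\log\lambda_j|$ and $|\log(\lambda_j/\lambda_{j'})|$, $j\neq j'$. Put $\kappa=q^2(1+2\theta^{-1}\log c)$. At most $\kappa$ integers interfere with themselves, and each integer interferes with at most $\kappa$ others.

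Suppose that there are more than $M(\kappa+1)$ returns. Choosing them one at a time, we find distinct returns $n_1,\dots,n_M$, none of which interferes with itself or with another. At the point $(f^{n_1}(z),\dots,f^{n_M}(z))$ of $X$, the $qM$ heights are positive and no two are within a factor $c$ of each other. This contradicts Theorem~\ref{MainScales}.
\end{proof}

\subsection{Specialization}
The following lemma is a standard consequence of $p$-adic interpolation \cite{Bell,Poonen}.

\begin{lem}\label{specialization}
Let $R\subset\C$ be a finitely generated ring. For $1\leq j\leq s$, let $f_j$ be an automorphism of $\A^{k_j}_R$ and let $z_j\in R^{k_j}$ be non-periodic. There is a ring homomorphism $R\to\Qbar$ under which every $z_j$ remains non-periodic.
\end{lem}

\begin{proof}
After localizing, we may assume that $R$ contains $1/2$ and is \'etale over a polynomial ring $\Z[u_1,\dots,u_e]$. Choose a maximal ideal, with residue field $\mathbb F$ of characteristic $p\geq3$, and let $\O$ be the ring of Witt vectors of $\mathbb F$. By Hensel's lemma, every lift to $\O$ of the residues of the $u_i$ extends to a homomorphism $R\to\O$. Taking algebraic lifts, we get a Zariski dense set of homomorphisms $R\to\O$ with algebraic image.

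Let $g$ be an automorphism of $\A^k_\O$ and let $z\in\O^k$. The map $g$ and its differential permute the finite set $(\O/p^2)^k\times\mathrm{GL}_k(\mathbb F)$. So there is $B\geq1$, depending only on $\mathbb F$ and $k$, such that $g^B(z)\equiv z\pmod{p^2}$ and $Dg^B(z)\equiv\mathrm{id}\pmod p$. The polynomial map $u\mapsto p^{-1}(g^B(z+pu)-z)$ is then congruent to the identity modulo $p$. By \cite[Theorem 1]{Poonen}, $n\mapsto g^{Bn}(z)$ is given by power series converging on $\Z_p$. If $z$ is periodic, these series take the value $z$ infinitely often. They are then constant, and $g^B(z)=z$.

Take one $B$ that works for all the $k_j$. Each condition $f_j^B(z_j)=z_j$ defines a proper closed subset of $\operatorname{Spec}R$. Any of the above homomorphisms that avoids these subsets has the required property.
\end{proof}

\subsection{Proof of Theorems \ref{MainCurve} and \ref{MainProduct}}
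Theorem~\ref{MainCurve} is the case $s=1$ of Theorem~\ref{MainProduct}, so we prove the latter. An automorphism of $\C^{k_j}$ of degree at most $D$ has an inverse of degree at most $D^{k_j-1}$ \cite{BCW}. Hence there are finitely many possibilities for $s$, for the dimensions $k_j$, and for the degrees $d_{j,\pm}=\deg f_j^{\pm1}$. We fix one.

The subvariety $V$ is the zero set of a bounded number of polynomials of degree at most $D$. Consider the coefficients of these polynomials and of the maps $f_j^{\pm1}$. The tuples for which the $f_j$ are regular automorphisms with the given degrees, and $\dim V<2s$, form a constructible set $T$ defined over $\Q$. Over a number field, partition $T$ into finitely many smooth, geometrically integral affine varieties $\Lambda$.

On each $\Lambda\times\A^k$, Proposition~\ref{canonical} applied to the $s$ factors gives $2s$ heights. Their multipliers $d_{j,+}>1$ and $d_{j,-}^{-1}<1$ are pairwise distinct. They are all positive at a point with no periodic component. Proposition~\ref{criterion} therefore gives a bound $N$ valid for all data defined over $\Qbar$.

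Now let $f$, $V$ and $z$ be complex. Let $R\subset\C$ be the ring generated by their coefficients and those of $f^{-1}$. Since $T$ is constructible, we may localize $R$ so that every homomorphism $R\to\Qbar$ gives a point of $T$. Choose such a homomorphism by Lemma~\ref{specialization}. Every return of the original orbit is a return of the specialized one, so there are at most $N$ of them. \qed

\subsection{Proof of Theorem \ref{MainPlane}}
We use the following facts from \cite{FM}. The automorphism group of $\C^2$ is the amalgamated product of the affine and triangular subgroups. The degree of a reduced word is the product of the degrees of its letters. A reduced word of positive even length is a regular automorphism.

Write $f$ as a reduced word. While its length is odd and at least $3$, conjugate it by its first letter. This shortens the word and does not increase the degree. We reach $f=\varphi\circ g\circ\varphi^{-1}$, where $g$ is regular, affine or triangular, $\deg g\leq D$, and $\varphi$ is an initial segment of the original word. In particular $\deg\varphi\leq D$. If $C=\{Q=0\}$ and $z'=\varphi^{-1}(z)$, then
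\[
\Rscr(f,z,C)=\{n\in\Z\mid Q\circ\varphi\circ g^n(z')=0\},\qquad\deg(Q\circ\varphi)\leq D^2 .
\]

If $g$ is regular, we apply Theorem~\ref{MainCurve}. Otherwise $\deg g^n\leq D$ for all $n\in\Z$. The polynomials $Q\circ\varphi\circ g^n$ then span a space of dimension at most $\binom{D^3+2}{2}$, on which composition with $g$ is an invertible linear map. So $n\mapsto Q\circ\varphi\circ g^n(z')$ is a linear recurrence whose order is bounded in terms of $D$. By Schmidt's theorem \cite{Schmidt}, its zero set is a union of points and arithmetic progressions whose number is bounded in terms of the order.

Finally, if $\Rscr(f,z,C)$ contains a progression $a+b\Z$ with $b\geq1$, then the orbit of $z$ lies in $C\cup f(C)\cup\dots\cup f^{b-1}(C)$ and is not Zariski dense. \qed

\subsection{Proof of Theorem \ref{MainSplit}}
Fix the degrees $d_j=\deg f_j$, and partition the space of tuples $(f_1,\dots,f_s,V)$ into finitely many affine varieties $\Lambda$. On $\Lambda\times(\P^1)^s$, the Call--Silverman canonical height \cite{CS} of the $j$-th coordinate is the height of a nef adelic line bundle \cite[Theorem 6.1.1]{YZ}. It is multiplied by $d_j$ under $(f_1,\dots,f_s)$, and it vanishes exactly when the $j$-th coordinate is preperiodic. Since $\dim V=s-1$, Proposition~\ref{criterion} applies with $q=s$. \qed

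\end{document}
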